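\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,left=3cm,right=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Thin monodromy in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hypergeometric monodromy group of the Dwork family is thin in every degree $n\geq4$, as conjectured by Sarnak. More generally, we decide between thinness and arithmeticity for all pairs $(x-1)^n$, $1+x^w+x^{2w}+\dots+x^n$ with $n\geq 4$.

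We also show that an integral maximally unipotent hypergeometric group of degree $n\geq4$ is thin whenever at least a third of its parameters $\beta_j$ equal $\frac12$. The $17$ thin maximally unipotent groups in $\Sp(6)$, found by Bajpai, Dona and Nitsche with a computer, are the case $n=6$ of these results. Our proofs need no computer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{se:intro}

Two tuples $\alpha,\beta\in(\mathbb{Q}\cap[0,1))^n$ with no common entry determine a hypergeometric differential operator
\[
z\prod_{j=1}^n(\theta+\alpha_j)-\prod_{j=1}^n(\theta+\beta_j-1),\qquad \theta=z\frac{d}{dz}.
\]
Continuing its solutions around the singular points $0,1,\infty$ produces the \emph{hypergeometric group} $\Gamma(f,g)$. This group is generated by the companion matrices $A,B$ of
\[
f(x)=\prod_{j=1}^n(x-e^{2\pi i\alpha_j}),\qquad g(x)=\prod_{j=1}^n(x-e^{2\pi i\beta_j}).
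\]
We shall use Levelt's theorem in the following form \cite[Thm.~3.5]{BH}: two invertible matrices with coprime characteristic polynomials $f,g$ whose difference has rank one are simultaneously conjugate to $A,B$.

Throughout, $f$ and $g$ are coprime products of cyclotomic polynomials with $f(0)/g(0)=(-1)^n$. Then $T=B^{-1}A$ is a transvection for even $n$ and a reflection for odd $n$, so that $\langle T\rangle$ is $\Z$ or $\Z/2\Z$ respectively. The group is \emph{maximally unipotent} if $f=(x-1)^n$.

\begin{defn}
Let $\mathrm G$ be the Zariski closure of $\Gamma=\Gamma(f,g)$. We call $\Gamma$ arithmetic or thin according as the index $[\mathrm G(\Z):\Gamma]$ is finite or infinite. We say that $\Gamma$ splits if its image in $\mathrm{PGL}_n(\C)$ is the free product of the images of $\langle T\rangle$ and $\langle B\rangle$.
\end{defn}

A group that splits equals $\langle T\rangle\ast\langle B\rangle$ if $-\one\notin\langle B\rangle$, and $\langle\pm T\rangle\ast_{\{\pm\one\}}\langle B\rangle$ otherwise.

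The best known test case for Sarnak's problem of separating the thin groups from the arithmetic ones is the \emph{Dwork family}
\begin{equation}\label{eq:dwork}
\alpha=(0,\dots,0),\qquad \beta=\Big(\frac1{n+1},\frac2{n+1},\dots,\frac n{n+1}\Big),
\end{equation}
which comes from the Calabi--Yau hypersurfaces $\sum_{i=0}^n x_i^{n+1}=t\prod_{i=0}^n x_i$. In \cite[Sect.~3.5]{Sa14} Sarnak predicted thinness for all even $n\geq4$, and pointed out that no infinite family of thin symplectic hypergeometric groups was known. Thinness of \eqref{eq:dwork} was proved for $n=4$ by Brav and Thomas \cite{BT}, for $n=6$ by Bajpai, Dona and Nitsche \cite{BDN21}, and in the orthogonal case $n=5$ by Bajpai and Nitsche \cite{BN}.

The main theorem of \cite{BDN21} gives $17$ thin maximally unipotent groups in $\Sp(6)$, seven of which were also treated by Singh and Singh \cite{SS}. The other $23$ are arithmetic \cite{bdss,BDN22}, and Riestenberg, Taha, Trettel and Wienhard \cite{RTTW} have recently settled the last three groups in $\Sp(6)$. Infinite thin families have been found in $\mathrm O(n-1,1)$ by Fuchs, Meiri and Sarnak \cite{FMS}, and in $\Sp_4(\R)$, over varying number fields, by Filip and Fougeron \cite{FF} and Filip \cite{Fil}. In all of these thinness results the real rank is at most three.

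\subsection{Methods}
As in \cite{BT,BDN21}, thinness is deduced from splitting, and splitting from ping pong between $\langle T\rangle$ and $\langle B\rangle$ on convex cones. What is new is the source of the cones, for which we give two constructions that work in all degrees.

When $B$ has finite order we let the group act on sequences. There $B$ is the shift, and $T$ adds a spike whose height is a finite difference of top order. A sequence consisting of a spike and a small remainder has differences of predictable sign around the spike. Pascal's rule then shows that, after any shift, the top difference dominates all the others. Hence the next spike dominates everything that came before it.

When $B$ has infinite order we factor $g/f$, and build $A$ and $-B$ as block triangular matrices out of smaller groups that preserve convex cones. These smaller groups need not be discrete. The block form is the series connection of linear systems theory, and is akin to the matrices for middle convolution in \cite{DR}.

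\subsection{Results}
Our first theorem confirms Sarnak's conjecture, together with its orthogonal analogue.

\begin{thm}\label{thm:dwork}
For every $n\geq4$ the hypergeometric group with parameters \eqref{eq:dwork} is thin. It is isomorphic to $\Z\ast\Z/(n+1)\Z$ for even $n$, and to $\Z/2\Z\ast\Z/(n+1)\Z$ for odd $n$.
\end{thm}

This is the case $w=1$ of a two-parameter family, attached by mirror symmetry to the Calabi--Yau $p$-fold cyclic covers of $\mathbb P^{n-1}$. We classify that family completely.

\begin{thm}\label{thm:covers}
Let $p\geq2$ and $w\geq1$ be integers with $n=(p-1)w\geq4$, and let
\[
f=(x-1)^n,\qquad g=1+x^w+x^{2w}+\dots+x^n.
\]
If $w$ is odd or $p=2$, then $\Gamma(f,g)$ splits and is thin. In all other cases it is arithmetic.
\end{thm}

In the next theorem $B$ has infinite order, and the group need not be maximally unipotent.

\begin{thm}\label{thm:products}
Let $n\geq4$. Suppose that $f=f_1\cdots f_r$ and $g=g_1\cdots g_r$ in $\R[x]$, where $r\geq2$ and each pair $(f_i,g_i)$ has one of the following forms:
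\begin{itemize}
\item[(a)] $(x-1,\ x+1)$;
\item[(b)] $\big((x-1)(x^2-2x\cos2\pi a+1),\ (x+1)(x^2-2x\cos2\pi b+1)\big)$ with $0\leq a<b\leq\frac12$;
\item[(c)] $\big((x-1)^d,\ 1+x^w+x^{2w}+\dots+x^d\big)$ with $d\geq3$ odd and $w\mid d$.
\end{itemize}
Then $\Gamma(f,g)$ is thin. It is isomorphic to $\Z\ast\Z$ for even $n$, and to $\Z/2\Z\ast\Z$ for odd $n$.
\end{thm}

\begin{cor}\label{cor:third}
Let $n\geq4$ and $f=(x-1)^n$. The group $\Gamma(f,g)$ is thin in each of the following cases.
\begin{enumerate}
\item At least $n/3$ of the parameters $\beta_j$ equal $\frac12$.
\item $g=\prod_i\frac{x^{d_i}-1}{x-1}$ with all $d_i$ even. These are the groups attached to Calabi--Yau complete intersections of hypersurfaces of even degrees in projective space.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), $g$ is the product of $(x+1)^r$, with $r\geq2$, and at most $r$ real quadratic factors. So we may use pairs of type (a), and of type (b) with $a=0$. In (2), apply Theorem~\ref{thm:dwork} if there is only one factor, and use pairs of types (a) and (c) otherwise.
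\end{proof}

\begin{rmk}
For even $n$ all these groups are Zariski dense in $\Sp(n)$, which has real rank $n/2$. We know of no earlier examples of thin hypergeometric groups with cyclotomic $f,g$ in real rank above three.
\end{rmk}

\section{Table of \texorpdfstring{$\Sp(4)$}{Sp(4)} and \texorpdfstring{$\Sp(6)$}{Sp(6)} cases}\label{se:table}

Table~\ref{tab:small} lists the thin groups that our results give for $n=4,6$, with the labels of \cite{BDN21}. Its first four rows make up the main theorem of that paper.

\begin{table}[ht]
\centering\small\renewcommand{\arraystretch}{1.3}
\caption{Specialization to degrees four and six}\label{tab:small}
\begin{tabular}{|c|p{6.8cm}|l|}
\hline
$n$ & Labels & Obtained from\\ \hline\hline
6 & A-1 to A-14 & Corollary~\ref{cor:third}(1)\\ \hline
6 & A-31 & Theorem~\ref{thm:covers}, $(p,w)=(2,6)$\\ \hline
6 & A-37 & Theorem~\ref{thm:dwork}\\ \hline
6 & A-38 & Theorem~\ref{thm:covers}, $(p,w)=(3,3)$\\ \hline
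6 & C-$k$ for $k=2$, 3, 5, 6, 8, 11--14, 16--18, 21--28, 37, 40, 43, 44, 48, 49, 54, 56 & Theorem~\ref{thm:products}, two pairs of type (b)\\ \hline
4 & 1--4, 27, 35 & Theorem~\ref{thm:products}, types (a) and (b)\\ \hline
4 & 10, 12 & Theorem~\ref{thm:covers}, $(p,w)=(5,1),(2,4)$\\ \hline
\end{tabular}
\end{table}

\section{Ping pong: methodology}\label{se:method}

\subsection{From splitting to thinness}
In Theorems~\ref{thm:dwork}--\ref{thm:products} we have $\tr A>\tr B$, so the next lemma applies to all of them.

\begin{lem}\label{lem:thin}
Let $n\geq4$ and $\tr A\neq\tr B$. If $n$ is even, the Zariski closure of $\Gamma=\Gamma(f,g)$ is $\Sp(n)$. If $n$ is odd and $\Gamma$ splits, it is $\mathrm O(n)$. For either parity, if $\Gamma$ splits then it is thin.
\end{lem}

\begin{proof}
In both cases $\Gamma$ has no diagonalizable subgroup of finite index, since it contains a transvection or a non-abelian free group. It is irreducible because $f,g$ are coprime \cite[Prop.~3.3]{BH}. Suppose that it permutes the summands of $\C^n=V_1\oplus\dots\oplus V_s$, $s\geq2$, necessarily transitively. If $T$ preserves every summand, then $A$ and $B$ induce the same $s$-cycle and both have trace $0$. If $T$ moves $V_i$, then $T-\one$ is injective on $V_i$, so the summands are lines and a subgroup of finite index is diagonal. Both are impossible. Hence $\Gamma$ is primitive, and it is infinite modulo scalars. By \cite[Thm.~6.5]{BH}, such a group with self-dual parameters has closure $\Sp(n)$ if $\det T=1$ and $\mathrm O(n)$ if $\det T=-1$.

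The group $\mathrm G(\Z)$ contains $\Z^2$. In the symplectic case, take two commuting transvections with independent directions. In the orthogonal case the invariant rational form is indefinite, since $\Gamma$ is infinite. As $n\geq5$ it is isotropic by Meyer's theorem, and the stabilizer of an isotropic vector contains a unipotent $\Z^{n-2}$. A group that splits contains no $\Z^2$, so it has infinite index.
\end{proof}

\subsection{Ping pong}
By Levelt's theorem we may realize $A,B$ on any convenient real vector space $V$. Write
\[
T=\one-v\otimes\lambda,\qquad v\in V,\quad\lambda\in V^*.
\]
Then $\lambda(v)=1-(-1)^n\in\{0,2\}$ and $Tv=\pm v$. Every $S\in\langle T\rangle\setminus\{\one\}$ has the form $\one-k\,v\otimes\lambda$ with $k$ a non-zero integer. Call $l\in\Z$ \emph{admissible} if $B^l\neq\pm\one$. We use the ping pong lemma in the following form.

\begin{lem}\label{lem:pp}
Let $K\subseteq V$ satisfy $v\in K=-K$. Suppose that
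\begin{equation}\label{eq:pp}
v\notin B^lK\qquad\text{and}\qquad SB^lK\subseteq K
\end{equation}
for all admissible $l$ and all $S\in\langle T\rangle\setminus\{\one\}$. Then $\Gamma$ splits.
\end{lem}

\begin{proof}
An element of the free product that is not conjugate into a factor is conjugate to one represented by $\gamma=B^{l_s}S_{s-1}\cdots S_1B^{l_1}S_0$, with $s\geq1$, all $l_i$ admissible and all $S_i\neq\one$. As $S_0v=\pm v$, we have $\gamma v\in B^{l_s}K$, so $\gamma v\neq\pm v$. Since $\det\gamma=\pm1$, the real operator $\gamma$ is not a scalar.
\end{proof}

\begin{lem}\label{lem:U}
Let $U\subseteq V$ be convex with $0\in U$. Suppose that, for every admissible $l$,
\begin{enumerate}
\item $|\lambda(B^lv)|\geq3$;
\item for all $\mu\in v+U$, the number $y=|\lambda(B^l\mu)|$ satisfies $y\geq1$ and $\pm y^{-1}B^l\mu\in U$.
\end{enumerate}
Then $\Gamma$ splits.
\end{lem}

\begin{proof}
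Let $K=\{\pm v\}\cup\{t\mu:|t|\geq3,\ \mu\in v+U\}$. On $B^lK$ we have $|\lambda|\geq3$, so $v\notin B^lK$. For $\mu\in v+U$ and $S=\one-k\,v\otimes\lambda$, put $t=-k\lambda(B^l\mu)$. Then $SB^l\mu=t(v+t^{-1}B^l\mu)$. Here $|t|\geq y\geq1$, with $|t|\geq3$ if $\mu=v$, and $t^{-1}B^l\mu\in U$ by convexity. Thus \eqref{eq:pp} holds.
\end{proof}

\subsection{Sequences and differences}\label{se:seq}
Let $h=\sum h_kx^k$ be monic of degree $m$ with $h_0=\pm1$. Let $V_h$ be the space of real sequences $\mu=(\mu_j)_{j\in\Z}$ with $\sum_kh_k\mu_{j+k}=0$ for all $j$. Put
\[
(B\mu)_j=\mu_{j+1},\qquad \nabla\mu_j=\mu_j-\mu_{j+1}.
\]
In the coordinates $(\mu_0,\dots,\mu_{m-1})$, define $A$ by polynomial extrapolation:
\[
A\mu=\big(\mu_1,\dots,\mu_{m-1},\ \mu_m-(-1)^m\nabla^m\mu_0\big).
\]
Then $A$ and $B$ are the transposed companion matrices of $(x-1)^m$ and $h$. The sequence $T\mu$ agrees with $\mu$ at $1,\dots,m-1$, so $T=\one-v\otimes\lambda$ with
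\begin{equation}\label{eq:vlambda}
v_0=1,\qquad v_1=\dots=v_{m-1}=0,\qquad \lambda(\mu)=\pm\nabla^m\mu_0 .
\end{equation}
As $\nabla^mv_0\in\{0,2\}$, the sign is $+$ whenever $\lambda(v)=2$.

An \emph{interval} is a set $[i,j]\subseteq\Z$ with $i<j$. Its \emph{length} is $j-i$, and its \emph{interior} consists of the points other than $i,j$. Put
\[
D_\mu[i,j]=(-1)^i\,\nabla^{j-i}\mu_i=\sum_{k=i}^j(-1)^k\binom{j-i}{k-i}\mu_k .
\]
We write $D$ for $D_\mu$. For $j-i\geq2$, Pascal's rule reads
\begin{equation}\label{eq:pascal}
D[i,j]=D[i,j-1]+D[i+1,j].
\end{equation}
We call $[i,j-1]$ and $[i+1,j]$ the \emph{children} of $[i,j]$, and $[i,j]$ a \emph{parent} of each. By \eqref{eq:vlambda}, $|\lambda(B^{-l}\mu)|=|D[-l,m-l]|$.

\section{Ping pong tables for the Dwork family}\label{se:dwork}

We prove Theorem~\ref{thm:dwork} together with the case $p=2$ of Theorem~\ref{thm:covers}. Let $N\geq3$ and $h=x^N-\varepsilon$ with $\varepsilon=\pm1$. Thus $V_h$ consists of the sequences with $\mu_{j+N}=\varepsilon\mu_j$, and $v$ is supported on the multiples of $N$. Let $U$ be the convex set of all $\nu\in V_h$ such that
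\begin{align}
|D_\nu(I)|&\leq1\qquad\text{for all intervals }I\subseteq[0,N],\label{eq:U1}\\
|\nabla\nu_i|+|\nabla\nu_j|&\leq1\qquad\text{for }0\leq i<j\leq N-1.\label{eq:U2}
\end{align}

\begin{prop}\label{pr:one}
Let $\mu\in v+U$ and $1\leq l\leq N-1$. Put $J=[-l,N-l]$ and $y=D(J)$. Then $y\geq1$ and $\pm y^{-1}B^{-l}\mu\in U$.
\end{prop}

\begin{proof}
Write $\mu=v+\nu$. On $J$ the sequence $v$ is non-zero only at the interior point $0$. If $I\subseteq J$ does not have $0$ in its interior, then $I$ or $I+N$ lies in $[0,N]$, so $|D_\nu(I)|\leq1$. Consequently
\[
D(I)\geq0\ \text{ if $0$ is an endpoint of $I$},\qquad |D(I)|\leq1\ \text{ if }0\notin I .
\]
If $0$ is interior to $I$, both children of $I$ contain $0$. So \eqref{eq:pascal} and induction on the length give $D(I)\geq0$ for all $I\subseteq J$ containing $0$. Any such $I$ can be enlarged to $J$ one point at a time through intervals with $0$ in their interior, and by \eqref{eq:pascal} no step decreases $D$. Hence
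\[
0\leq D(I)\leq y\qquad\text{whenever }0\in I\subseteq J .
\]

Next, $D[0,1]\geq1-|\nabla\nu_0|$ and $D[-1,0]\geq1-|\nabla\nu_{N-1}|$. By \eqref{eq:U2},
\begin{equation}\label{eq:middle}
y\geq D[-1,1]=D[-1,0]+D[0,1]\geq1 .
\end{equation}
Thus $|D(I)|\leq y$ for every $I\subseteq J$, which is \eqref{eq:U1} for $\pm y^{-1}B^{-l}\mu$.

Finally, an interval $I\subseteq J$ of length one that avoids $0$ has $|D(I)|=|\nabla\nu_i|$ for some $1\leq i\leq N-2$. By \eqref{eq:U2} this is at most $D[0,1]$ and at most $D[-1,0]$. So these two are the largest first differences on $J$ in absolute value. Their sum is at most $y$ by \eqref{eq:middle}, which is \eqref{eq:U2} for $\pm y^{-1}B^{-l}\mu$.
\end{proof}

Since $B^N=\varepsilon\one$, Proposition~\ref{pr:one} gives condition (2) of Lemma~\ref{lem:U}. Condition (1) holds because $D_v[-l,N-l]=\binom Nl\geq3$.

For $\varepsilon=-1$ and $N=n$ we conclude that $\Gamma((x-1)^n,x^n+1)$ splits. For $\varepsilon=1$ and $N=n+1$, the constant sequences are fixed by $A$ and $B$ and are annihilated by all differences. So $\lambda$ and $U$ descend to the quotient $V$ of $V_h$ by the constants, and both conditions hold there. On $V$ the operators $A,B$ differ by rank one, and their characteristic polynomials are $(x-1)^n$ and $1+x+\dots+x^n$. They therefore generate the Dwork group, which splits. Here $B$ has order $n+1$ and no power of it is $-\one$. Lemma~\ref{lem:thin} completes the proof of Theorem~\ref{thm:dwork} and of the case $p=2$ of Theorem~\ref{thm:covers}. \qed

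\section{Ping pong tables for cyclic covers}\label{se:covers}

Here we finish the proof of Theorem~\ref{thm:covers}. Let $p\geq3$ and $N=pw=n+w$. Until Section~\ref{se:arith} we assume that $w\geq3$ is odd, so that $n\geq2w\geq6$.

\subsection{The table}
Take $h=g$ in Section~\ref{se:seq}. The sequences in $V=V_g$ satisfy
\begin{equation}\label{eq:rel}
\mu_j+\mu_{j+w}+\dots+\mu_{j+n}=0
\end{equation}
and have period $N$. We have $v_j=1$ for $j\equiv0$ and $v_j=-1$ for $j\equiv-w\pmod N$, and $v_j=0$ otherwise. As in \cite{BT,BDN21}, an involution will halve the work. Put $(E\mu)_j=-\mu_{n-j}$. Since $w$ is odd,
\begin{equation}\label{eq:E}
Ev=v,\qquad EBE=B^{-1},\qquad D_{E\mu}[i,j]=D_\mu[-w-j,-w-i].
\end{equation}
With $t^-=\max(-t,0)$, define
\[
\|\nu\|=\max_{1\leq b\leq n}\ \max_{Z\subseteq\{0,\dots,n-b\}}\Big|\sum_{i\in Z}\nabla^b\nu_i\Big|,\qquad
\rho(\nu)=\sum_{d=2}^{n-1}(1+\nabla^d\nu_0)-\sum_{i=1}^{n-1}(\nabla\nu_i)^-,
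\]
and let
\[
U=\{\nu\in V:\ \|\nu\|\leq1,\ \rho(\nu)\geq0,\ \rho(E\nu)\geq0\}.
\]
This set is $E$-invariant and contains $0$, and it is convex because $\rho$ is concave. If $\|\nu\|\leq1$, then the terms of the first sum in $\rho(\nu)$ are non-negative and the second sum is at most $1$. In that case
\begin{equation}\label{eq:easy}
\rho(\nu)\geq0\quad\text{as soon as some of the terms $1+\nabla^d\nu_0$ add up to at least $1$.}
\end{equation}

\begin{prop}\label{pr:two}
Let $\mu\in v+U$ and $1\leq l\leq N-1$. Put $J=[-l,n-l]$ and $y=D(J)$. Then $y\geq1$, and $\xi=y^{-1}B^{-l}\mu$ satisfies $\pm\xi\in U$.
\end{prop}

By \eqref{eq:E}, replacing $(\mu,l)$ with $(E\mu,N-l)$ preserves $y$ and replaces $\xi$ with $E\xi$. So we may assume $l\leq N/2$. For such $l$ we have $D_v(J)\geq\binom nl\geq3$. Hence the proposition and Lemmas~\ref{lem:U} and~\ref{lem:thin} show that $\Gamma(f,g)$ splits and is thin.

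To prove the proposition, write $\mu=v+\nu$. We claim that, for each $b\geq1$,
\begin{equation}\label{eq:segments}
\Big|\sum_{i\in Z}\nabla^b\nu_i\Big|\leq1
\end{equation}
whenever the intervals $[i,i+b]$, $i\in Z$, all lie in the same one of the three \emph{segments} $[-N,-w]$, $[-w,0]$, $[0,n]$. For the outer segments this follows from $\|\nu\|\leq1$ and periodicity. For the middle one, \eqref{eq:rel} gives $\nabla^b\nu_i=-\sum_{k=1}^{p-1}\nabla^b\nu_{i+kw}$, and the indices $i+kw$ are distinct elements of $\{0,\dots,n-b\}$. The same relation gives
\begin{equation}\label{eq:second}
D[-1,0]=1+\sum_{k=1}^{p-1}\nabla\nu_{kw-1},\qquad
D[-1,1]=2+\nabla\nu_0+\sum_{k=1}^{p-1}\nabla\nu_{kw-1}.
\end{equation}
Thus $1\leq D[-1,1]\leq3$, and by \eqref{eq:E} the same bounds hold for $D[-w-1,-w+1]$.

Call $0$ and $-w$ the \emph{spikes}. They are the only points of $J$ at which $v$ can be non-zero, and $(-1)^jv_j=1$ at both. Call an interval $I\subseteq J$ \emph{crossing} if it has a spike in its interior. We have the following two facts.
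\begin{itemize}
\item[(F1)] If $I$ is not crossing, then $D(I)$ differs by at most $1$ from the number of spikes among its endpoints.
\item[(F2)] If $I$ is crossing, then $D(I)\geq1$.
\end{itemize}
Indeed, (F1) follows from \eqref{eq:segments}. We have just seen (F2) for length $2$. A longer crossing interval has a crossing child, and its other child contains a spike, so (F2) follows by induction from \eqref{eq:pascal} and (F1). In particular $D(I)\geq0$ whenever $I$ contains a spike, and $y\geq1$.

\subsection{The case \texorpdfstring{$l=1$}{l=1}}
Put $a_0=D[-1,0]$, and $a_d=D[0,d]=1+\nabla^d\nu_0$ for $1\leq d\leq n-1$. These numbers are non-negative, and by \eqref{eq:pascal}
\[
\nabla^b\mu_{-1}=-(a_0+\dots+a_{b-1})\quad(1\leq b\leq n),\qquad y=a_0+\dots+a_{n-1}.
\]
We know that $a_0+a_1\geq1$. From $\rho(\nu)\geq0$ and \eqref{eq:second} we also get $a_0+a_2+\dots+a_{n-1}\geq1$. Hence
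\begin{equation}\label{eq:gain}
y\geq1+a_b\qquad(1\leq b\leq n-1).
\end{equation}

For $b\leq n-1$, the differences of order $b$ on $J$ are $\nabla^b\mu_{-1}$, then $a_b$, and then $\nabla^b\nu_i$ for $1\leq i\leq n-1-b$. Let $s$ be a sum of differences of the last kind. As $\|\nu\|\leq1$, we have $s\leq1$ and $a_b+s=1+\nabla^b\nu_0+s\geq0$. So every sum of differences of order $b$ on $J$ lies between $-(a_0+\dots+a_b)\geq-y$ and $a_b+1\leq y$. The only difference of order $n$ is $-y$. Thus $\|\xi\|\leq1$.

Four values of $\rho$ remain to be checked. Since $\nabla^2\xi_0\leq0$, \eqref{eq:easy} gives $\rho(-\xi)\geq0$. Next, using $\rho(\nu)\geq0$ and $\nabla\mu_0=a_1\geq0$,
\[
y(1+\nabla^2\xi_0)=a_2+\dots+a_{n-1}\geq\sum_{i=1}^{n-1}(\nabla\nu_i)^-\geq\sum_{i=0}^{n-2}(\nabla\mu_i)^-=y\sum_{i=1}^{n-1}(\nabla\xi_i)^-,
\]
so $\rho(\xi)\geq0$. Finally, by (F1) and \eqref{eq:gain},
\[
y\,|\nabla^2(E\xi)_0|+y\,|\nabla^{n-1}(E\xi)_0|=|D[n-3,n-1]|+a_{n-1}\leq y .
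\]
So the terms $d=2$ and $d=n-1$ in \eqref{eq:easy} give $\rho(\pm E\xi)\geq0$.

\subsection{The case \texorpdfstring{$2\leq l\leq N/2$}{l>1}}
Now $n-l\geq(n-w)/2>1$, so $[-2,2]\subseteq J$. For $2\leq d\leq n$ let $R_d$ be the sum of $D(I)$ over the crossing intervals of length $d$; thus $R_n=y$. Expand each term of $R_{d+1}$ by \eqref{eq:pascal}. All resulting terms are non-negative. Each crossing interval of length $d$ occurs at least once, and it occurs twice if it lies in the interior of $J$. For $d\leq n-2$ some crossing interval of length $d$ does lie in the interior, so $R_{d+1}\geq R_d+1$ by (F2). Therefore
\begin{equation}\label{eq:slack}
y\geq R_d+(n-1-d)\qquad(2\leq d\leq n-1).
\end{equation}

\emph{The norm.} Fix $b\leq n-1$, and consider a sum of differences $\nabla^b\mu_i$ over distinct intervals $[i,i+b]\subseteq J$. We must bound its absolute value by $y$.

Take first the intervals that contain a spike interior to $J$. For these $(-1)^i\nabla^b\mu_i\geq0$, so their contribution is bounded in absolute value by the sum of $D$ over those with $i$ of one parity. Each of them has a crossing parent in $J$, on which $D$ is at least as large. These parents are distinct, because the two children of an interval have left endpoints of opposite parity. So the contribution is at most $R_{b+1}$.

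The remaining intervals avoid $0$ and are not crossing. If $b\geq n-2$ there are none, and we are done. Otherwise, by \eqref{eq:slack}, it suffices to bound their contribution by $n-2-b$. By \eqref{eq:segments} it is always at most $3$: for $l\neq w$ they lie in three segments and contain no spike, while for $l=w$ they lie in two segments and at most one of them contains a spike. This settles $b\leq n-5$.

For $b\in\{n-4,n-3\}$ we have $b\geq2$, so the number of remaining intervals is at most
\[
\max(l-b,0)+\max(n-l-b,0)\leq n-2-b .
\]
Each contributes at most $1$, unless it contains $-w$. That requires $l=w>b\geq n-4$, which forces $n=6$, $l=w=3$ and $b=2$. In this case both $[-2,1]$ and $[-1,2]$ lie in the interior of $J=[-3,3]$. So $R_4\geq R_3+2$ and $y\geq R_3+3$, which is enough. Hence $\|\xi\|\leq1$.

\emph{The values of $\rho$.} Fix either endpoint of $J$, and let $I_d\subseteq J$ be the interval of length $d$ containing it. By (F1) and the bounds after \eqref{eq:second}, $|D(I_2)|\leq3$. We claim that
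\[
y-|D(I_d)|\geq n-1-d\qquad(d=3,4).
\]
If $I_d$ is crossing, this follows from \eqref{eq:slack}. If $I_d$ is neither crossing nor equal to $[-w,0]$, then $|D(I_d)|\leq2\leq R_3\leq R_4$, and \eqref{eq:slack} applies again. If $I_d=[-w,0]$, then $d=w=3$ and $0\leq D(I_3)=D[-3,1]-D[-2,1]\leq R_4-1$, so we use \eqref{eq:slack} for $R_4$. This proves the claim, and
\[
\sum_{d=2}^4\big(y-|D(I_d)|\big)\geq(y-3)+(n-4)+(n-5)\geq y .
\]
By \eqref{eq:easy}, the left endpoint gives $\rho(\pm\xi)\geq0$ and the right one gives $\rho(\pm E\xi)\geq0$. Proposition~\ref{pr:two} is proved. \qed

\subsection{The arithmetic cases}\label{se:arith}
Let $w$ be even and $p\geq3$. Then $n$ is even, so $\Gamma$ is Zariski dense in $\Sp_\Omega$ for an integral symplectic form $\Omega$, by Lemma~\ref{lem:thin}. We use the criterion of Bajpai, Dona and Nitsche \cite[Lemma~1]{BDN22}, which rests on \cite{SV}: in degree at least $4$, a Zariski dense subgroup of $\Sp_\Omega(\Z)$ has finite index if it contains two transvections whose directions are linearly independent and $\Omega$-orthogonal.

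Both $e^{2\pi i/N}$ and $e^{4\pi i/N}$ are roots of $g$, so $\sigma=B^{N/2}$ is an involution different from $\pm\one$. The vector $v$ of \eqref{eq:vlambda} is cyclic for $B$, hence $v$ and $\sigma v$ are independent. Moreover $\Omega(v,\sigma v)=\Omega(\sigma v,\sigma^2v)=-\Omega(v,\sigma v)$, so this number is zero. The criterion applies to $T$ and $\sigma T\sigma^{-1}$, and the proof of Theorem~\ref{thm:covers} is complete. \qed

\section{Ping pong tables for products}\label{se:products}

We turn to Theorem~\ref{thm:products}. In this section we write $L=-B$.

\subsection{Positive pairs}
Call a pair of real polynomials \emph{positive} if they are the characteristic polynomials of invertible real operators $A,B$ such that
\[
T=B^{-1}A=\one-v\otimes\lambda,\qquad\lambda(v)=2,\qquad\lambda(\gamma v)>0\ \text{ for all }\gamma\in\langle A,L\rangle=\langle-T,L\rangle .
\]

\begin{lem}\label{lem:positive}
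The pairs \textup{(a)}, \textup{(b)}, \textup{(c)} of Theorem~\ref{thm:products} are positive.
\end{lem}

\begin{proof}
For (a), take $A=L=1$ on $\R$.

For (b) we use the classical picture behind Clausen's identity. As $a<b$, there is a hyperbolic triangle with angles $\frac\pi2$, $\frac\pi2-\pi b$, $\pi a$, a zero angle meaning an ideal vertex. Number its sides so that these angles lie between the sides $\{1,2\}$, $\{1,3\}$, $\{2,3\}$ respectively. Let $s_1,s_2,s_3$ be the reflections in the sides, acting on $\R^3$ with a form $(\cdot,\cdot)$ of signature $(+,-,-)$. Put $A=s_3s_2$ and $L=s_3s_1$. Their eigenvalues are $1,e^{\pm2\pi ia}$ and $1,-e^{\pm2\pi ib}$, as required. Let $v$ represent the vertex with the right angle, with $(v,v)=2$, and let $\lambda=(v,\cdot)$. Then $-T=s_1s_2$ is the half-turn $v\otimes\lambda-\one$. The reflections preserve the open half of the light cone that contains $v$, and $\lambda$ is positive on it.

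For (c), take $V$, $U$ and $N$ from Section~\ref{se:dwork} if $w\in\{1,d\}$, and from Section~\ref{se:covers} otherwise. Since $d$ is odd, we have $L^N=\one$ and $\lambda(v)=2$, and the sign in \eqref{eq:vlambda} is $+$. So the number $y$ in Propositions~\ref{pr:one} and~\ref{pr:two} equals $\lambda(L^{-l}\mu)$. Let
\[
W=\{t\mu:\ t>0,\ \mu\in v+U,\ \lambda(\mu)>0\}.
\]
For $N\nmid l$ the propositions show that $\lambda>0$ on $L^lW$. They also give $-TL^lW\subseteq W$, because $-T\eta=\lambda(\eta)v-\eta$ and $\lambda(-T\eta)=\lambda(\eta)$ for all $\eta\in V$. Now $-T$ is an involution fixing $v\in W$. By induction on reduced words, the orbit of $v$ lies in $\bigcup_lL^lW$, where $\lambda>0$.
\end{proof}

\subsection{The table}
For each $i$ choose $V_i,A_i,L_i,v_i,\lambda_i$ exhibiting $(f_i,g_i)$ as positive, and put $u_i=L_iv_i$. Let $C_i$ be the set of non-empty linear combinations, with positive coefficients, of vectors in the orbit $\langle A_i,L_i\rangle v_i$. This is an invariant convex cone containing $v_i$ and $u_i$, and
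\begin{equation}\label{eq:block}
A_i+L_i=u_i\otimes\lambda_i,\qquad A_iv_i=L_iv_i=u_i,\qquad\lambda_i(v_i)=2,\qquad\lambda_i>0\text{ on }C_i .
\end{equation}
On $V=V_1\oplus\dots\oplus V_r$ define
\[
(Ax)_i=A_ix_i+u_i\sum_{j>i}\lambda_j(x_j),\qquad
(Lx)_i=L_ix_i+u_i\sum_{j<i}\lambda_j(x_j),\qquad
(\Delta x)_i=(-1)^{i-1}x_i .
\]
Put $u=(u_1,\dots,u_r)$, $v=\Delta(v_1,\dots,v_r)$ and $\lambda(x)=\sum_i\lambda_i(x_i)$. From \eqref{eq:block} we get $A+L=u\otimes\lambda$ and $Lv=u$. The block triangular operators $A$ and $B=-L$ have characteristic polynomials $f$ and $g$. So they generate $\Gamma(f,g)$ by Levelt's theorem, and $T=\one-v\otimes\lambda$.

Let $Q=C_1\times\dots\times C_r$. Then $AQ\subseteq Q$ and $LQ\subseteq Q$. Our table is
\[
K=\pm\big(\Delta Q\cap L^{-1}Q\big),
\]
which contains $v$. We verify \eqref{eq:pp} for all $l\neq0$.

\subsection{Positive powers}\label{se:pos}
For $l\geq1$ we have $B^lK\subseteq\pm Q$. As $r\geq2$, the vector $v$ is not in $\pm Q$. So $v\notin B^lK$, and in particular $B^l\neq\pm\one$.

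Let $x\in Q$ and $S=\one-k\,v\otimes\lambda$ with $k$ a non-zero integer. Up to sign, $Sx$ is one of the two vectors $z=|k|\lambda(x)v\pm x$. The $i$-th component of $\Delta z$ has the form $|k|\lambda(x)v_i\pm x_i$. It lies in $C_i$, because $|k|\lambda(x)\geq\lambda_i(x_i)$ and
\[
\lambda_i(x_i)v_i-x_i=L_i^{-1}A_ix_i\in C_i .
\]
Likewise $Lz=|k|\lambda(x)u\pm Lx$ lies in $Q$, because $\lambda(x)u-Lx=Ax\in Q$. Hence $Sx\in K$.

\subsection{Negative powers}
Put $\lambda_i'=\lambda_iL_i^{-1}=\lambda_iA_i^{-1}$. The relations \eqref{eq:block} remain true, with the same cone $C_i$, when $(A_i,L_i,v_i,u_i,\lambda_i)$ is replaced by $(A_i^{-1},L_i^{-1},u_i,v_i,\lambda_i')$. Mark with a hat the objects built from the new data. We claim that
\[
\hat L=\Delta L^{-1}\Delta,\qquad\hat A=\Delta A^{-1}\Delta .
\]
Indeed, $z=\Delta\hat L\Delta x$ has components $z_i=L_i^{-1}x_i-t_iv_i$, where $t_i=\sum_{j<i}(-1)^{i-j-1}\lambda_j'(x_j)$. Then $\lambda_i(z_i)=\lambda_i'(x_i)-2t_i=t_{i+1}-t_i$. So $\sum_{j<i}\lambda_j(z_j)=t_i$, and $Lz=x$. The computation for $A$ is the same with the order of the indices reversed.

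It follows that $M=\Delta L$ satisfies
\[
MB^{-1}M^{-1}=\hat B,\qquad MT^{-1}M^{-1}=\hat T,\qquad Mv=\hat v,\qquad MK=\hat K .
\]
Hence Section~\ref{se:pos}, applied to the new data, gives \eqref{eq:pp} for $l\leq-1$. Lemmas~\ref{lem:pp} and~\ref{lem:thin} now prove Theorem~\ref{thm:products}. \qed

\section{Remarks on open cases}\label{se:open}

Our results account for every thin maximally unipotent group in $\Sp(6)$, but they do not classify such groups in general degree. Already for $n=4$ they miss one thin example of \cite{BT}, namely $g=x^4-x^2+1$.

The constant $\frac13$ in Corollary~\ref{cor:third} is the limit of the method of Section~\ref{se:products}. That method makes all the numbers $\lambda(L^kv)$, $k\geq1$, positive. For $g=(x+1)^r(x^2+1)^s$ with $s>r$, the largest Jordan blocks of $L$ belong to the eigenvalues $\pm i$, and these numbers change sign. We do not know whether a smaller positive proportion of parameters equal to $\frac12$ forces thinness for large $n$.

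\end{document}
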